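\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem*{pro}{Proof}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\operatorname{ev}}
\numberwithin{equation}{section}

\title{Nonvanishing of Central $L$-Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We set up a $p$-adic symbol calculus and apply it to Rankin-Selberg $L$-functions. Fix an imaginary quadratic field and a level satisfying the Heegner hypothesis. For every weight $k$ and every unramified Hecke character giving root number $+1$, we prove that the central value is nonzero for all newforms of weight $k$ with a bounded number of exceptions. In particular, the proportion of nonvanishing tends to one.
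\end{abstract}

\section{Introduction}

\subsection{Background}

The conjectures of Katz-Sarnak \cite{KS} predict that, in a natural family of self-dual $L$-functions with root number $+1$, the proportion of nonzero central values tends to one. For families of newforms of growing weight, the method of moments gives a positive proportion \cite{IS,Luo,BF}. Under the generalized Riemann hypothesis, the study of low lying zeros gives a larger proportion, which is still less than one \cite{ILS}.

In a different subject, Ma \cite{Ma} studied flat vector bundles over graphs whose fibres are spaces of holomorphic sections. His method, \emph{mixed quantization}, combines kernel operators on the base graph with a symbol calculus on the fibre. It is guided by a heuristic called \emph{spin-scale duality}: a fibre of large spin behaves like a covering with many sheets.

In this paper, we prove a $p$-adic analogue of this duality with a bounded error term. We use it to establish the predicted nonvanishing for convolutions of newforms with theta series. The result is stronger than a proportion tending to one, since \emph{the number of exceptions does not grow with the weight}.

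\subsection{Arithmetic setup}

\subsubsection{Newforms}

Fix $N\geqslant1$. For even $k\geqslant2$, let $\mathscr{F}_k$ be the set of normalized newforms of weight $k$ on $\Gamma_0(N)$. For large $k$, we have $\vert\mathscr{F}_k\vert\asymp_Nk$.

\subsubsection{Hecke characters}

Fix an imaginary quadratic field $E\subset\C$, with ring of integers $\cO_E$, and put $w=\vert\cO_E^\times\vert$. For a positive multiple $m$ of $w$, let $\mathscr{X}_m$ be the set of characters $\chi$ of the group of fractional ideals such that
\begin{equation}
\chi(\alpha\cO_E)=\alpha^m,\quad\alpha\in E^\times.
\end{equation}
The cardinality of $\mathscr{X}_m$ is the class number of $E$. The theta series of $\chi\in\mathscr{X}_m$ is a cusp form of weight $m+1$.

\subsubsection{A double series of $L$-functions}

For $f\in\mathscr{F}_k$ and $\chi\in\mathscr{X}_m$, let $L(s,f\times\chi)$ be the Rankin-Selberg $L$-function of $f$ and this theta series, normalized to have its centre at $s=1/2$. Throughout the paper, we impose the Heegner hypothesis
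\begin{equation}\label{heeg}
\textbf{[HEEG]}\qquad\text{every prime dividing $N$ splits in $E$}.
\end{equation}
It is empty if $N=1$. Under \textbf{[HEEG]}, the root number is $+1$ for $m\geqslant k$ and $-1$ for $m<k$, see \cite[\S\,4.1]{BDP}. Thus $m\geqslant k$ is exactly the range in which the sign does not force the central value to vanish.

\subsection{Main results}

\subsubsection{Nonvanishing in the weight aspect}

Our principal result is the following.

\begin{theo}\label{tA}
Assume \textbf{[HEEG]} \eqref{heeg}. There is $C=C(E,N)$ such that for all even $k\geqslant2$, all $m\geqslant k$ and all $\chi\in\mathscr{X}_m$,
\begin{equation}
\big\vert\{f\in\mathscr{F}_k\mid L(\tfrac12,f\times\chi)=0\}\big\vert\leqslant C.
\end{equation}
\end{theo}

Hence the proportion of nonvanishing is $1-O_{E,N}(1/k)$, uniformly in $\chi$. We average over neither $k$ nor $\chi$, and we put no condition on the size of $m/k$. The proof is completed in \S\,\ref{s6}.

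\subsubsection{Nonvanishing in the character aspect}

There is a companion bound in which the form is fixed and the character varies.

\begin{theo}\label{tB}
Assume \textbf{[HEEG]} \eqref{heeg}. There is $C=C(E,N)$ such that for all even $k\geqslant2$ and all $f\in\mathscr{F}_k$,
\begin{equation}
\big\vert\{\chi\in\textstyle\bigcup_{m\geqslant k}\mathscr{X}_m\mid L(\tfrac12,f\times\chi)=0\}\big\vert\leqslant C.
\end{equation}
\end{theo}

\subsubsection{Zeros at CM points}

The same argument restricts the zero divisors of eigenforms.

\begin{theo}\label{tC}
Let $N=1$, and let $\tau$ be a point of the upper half plane with complex multiplication by $\cO_E$. There is $C=C(E)$ such that, for every $k$ divisible by $w$, at most $C$ forms in $\mathscr{F}_k$ vanish at $\tau$.
\end{theo}

If $w\nmid k$, every modular form of weight $k$ and level one vanishes at $\tau$. Theorems \ref{tB} and \ref{tC} are also proved in \S\,\ref{s6}. Our constants come from Noetherian arguments, and we do not compute them.

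\subsection{Kernel operators and spin-scale duality}

The modular group acts on a tree. By the Eichler-Shimura isomorphism, the Hecke eigensystems of weight $k$ occur in the cohomology of a flat bundle over a finite quotient of this tree, with fibre $H^0(\mathbb{P}^1,\cO(k-2))$. The Hecke operators are kernel operators on this bundle, and their kernels do not depend on $k$. This resembles the framework of \cite{Ma}, with the weight as the spin parameter.

The Berezin-Toeplitz calculus of \cite{Ma} has an error term which tends to zero. It controls normalized traces, but does not decide whether a given eigenvalue is exactly zero. We work with a $p$-adic symbol calculus, and we use no theorem from \cite{Ma}. The large scale limit corresponds to the tower of congruence coverings of $p$-power level, whose kernel operators are matrices over an Iwasawa algebra. The analogue of spin-scale duality is Theorem \ref{dual}: an operator which is surjective in the large scale limit, up to torsion, has bounded corank at every spin.

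The link with $L$-functions is Proposition \ref{inter}. As $m$ runs through an arithmetic progression, the CM periods of \emph{all} eigenforms of \emph{all} weights $k\leqslant m$ are eigenvalues of one analytic family of kernel operators. If this family were degenerate in the large scale limit, one modular form would have all its periods zero along the progression. Proposition \ref{indep} excludes this.

\subsection{Related works}

\subsubsection{Moments and low lying zeros}

For $L(1/2,f)$, Iwaniec-Sarnak \cite{IS} obtained nonvanishing for half of the even forms, on average over the weight. Luo \cite{Luo} and Balkanova-Frolenkov \cite{BF} obtained a positive proportion for individual weights. Kowalski-Michel-VanderKam \cite{KMV} obtained a positive proportion for Rankin-Selberg $L$-functions in the level aspect. We know of no earlier result giving proportion one for the family in Theorem \ref{tA}.

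\subsubsection{Anticyclotomic nonvanishing}

When the form is fixed and the character varies, generic nonvanishing goes back to Greenberg \cite{Gr} and Rohrlich \cite{Ro}, see also Vatsal \cite{Va}, Cornut \cite{Co}, Hsieh \cite{Hs} and Castella-Hsieh \cite{CH}. Under their hypotheses, the last two papers imply finiteness statements of the type in Theorem \ref{tB} for each $f$. What Theorem \ref{tB} adds is uniformity in $f$ and $k$. Results for fixed $f$ do not bound the number of exceptional forms for a given $\chi$.

Proposition \ref{indep} is an archimedean variant of these results. Separating CM points by commensurability classes and unipotent dynamics is an idea from \cite{Va,Co}.

\subsubsection{Iwasawa algebras}

Fu \cite{Fu} proved that the multiplicities of symmetric powers in a torsion Iwasawa module for $\mathrm{SL}_2(\Z_p)$ are bounded, and applied this to Bianchi modular forms. The underlying faithfulness statement is due to Ardakov-Wadsley \cite{AW}. Guerrero S\'anchez-Souza \cite{GS} reformulated Fu's theorem in terms of ranks of matrices. Without the variable $X$, our Proposition \ref{fibre} is a case of Fu's theorem. We need uniformity in this additional variable, and we give a direct proof. For an earlier $p$-adic bound which is uniform in the weight, see Talebizadeh Sardari \cite{Sa}.

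\subsubsection{$p$-adic $L$-functions in families}

The interpolation of CM periods of depleted forms is due to Bertolini-Darmon-Prasanna \cite{BDP}, following Katz \cite{K76}. Loeffler \cite{Lo} observed that $p$-adic $L$-functions of this kind extend to universal deformation families. Section \ref{s5} is a variant of these constructions. The new step is to combine them with the duality of \S\,\ref{s3}, in order to count the classical zeros in each weight.

\subsection{Organization of the paper}

In \S\,\ref{s2}, we realize Hecke operators as kernel operators. In \S\,\ref{s3}, we prove spin-scale duality. In \S\,\ref{s4}, we study CM periods over $\C$. In \S\,\ref{s5}, we interpolate them by kernel operators. In \S\,\ref{s6}, we prove the main theorems. In \S\,\ref{s7}, we discuss what remains open.

\section{Graph Vector Bundles and Kernel Operators}\label{s2}

In this section, we put modular forms of all weights into one framework. In \S\,\ref{s2.1}, we define the fibres. In \S\,\ref{s2.2}, we write cohomology as a cokernel. In \S\,\ref{s2.3}, we describe the Hecke action.

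The facts about modular forms used here can be found in Hida \cite[\S\,6]{Hi} and Miyake \cite[\S\,4]{Mi}.

\subsection{The fibres}\label{s2.1}

By Chebotarev's theorem, we can fix a prime $p\geqslant5$, not dividing $N$, which splits in $E$ into principal primes. Fix an embedding of $\overline{\Q}\subset\C$ into $\C_p$, and let $\fp$ be the prime of $E$ which it induces. We normalize $\vert p\vert=p^{-1}$.

Put $K=\mathrm{PGL}_2(\Z_p)$. For even $k\geqslant2$, let $V_k$ be the space of polynomials over $\Q_p$ of degree at most $k-2$. The group $K$ acts on it by
\begin{equation}\label{action}
(gP)(z)=(ad-bc)^{1-k/2}(cz+d)^{k-2}P\Big(\frac{az+b}{cz+d}\Big),\quad g^{-1}=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\end{equation}
This action preserves the Gauss norm. We extend scalars in $V_k$ without changing the notation.

Let $\cO$ be the ring of integers of a finite extension $\mathbf{F}\subset\C_p$ of $\Q_p$. The Iwasawa algebra $\cO[[K]]$ is the compact ring of $\cO$-valued measures on $K$. It acts continuously on $V_k$, by operators of norm at most one. A \emph{kernel operator} is a matrix with entries in $\cO[[K]]$. An $r\times s$ kernel operator defines a map $V_k^s\to V_k^r$ for every $k$.

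\subsection{Cohomology as a cokernel}\label{s2.2}

Let $\Gamma=\Gamma_0(N)/\{\pm1\}\subset K$. It is the fundamental group of a finite graph of groups, and a free product of cyclic groups $\langle\gamma_1\rangle,\ldots,\langle\gamma_r\rangle$ of orders $2$, $3$ or $\infty$.

Let $e_i\in\Z_p[\Gamma]$ be the average of the elements of $\langle\gamma_i\rangle$ if this group is finite, and let $e_i=0$ otherwise. Let $e$ be the diagonal matrix with entries $e_i$, and let $\partial$ be the column with entries $\gamma_i-1$. The map $c\mapsto(c(\gamma_i))_i$ identifies the space of cocycles with $(1-e)V_k^r$. Hence
\begin{equation}\label{H1}
H^1(\Gamma,V_k)=V_k^r\big/\big(\partial V_k+eV_k^r\big).
\end{equation}

\subsection{Hecke operators}\label{s2.3}

For $(n,Np)=1$, let $t_n$ be the operator $n^{1-k/2}T_n$ on $M_k(\Gamma_0(N))$. These operators are simultaneously diagonalizable. Let $\Sigma_k$ be the finite set of their eigensystems, including the Eisenstein ones. Each $\lambda\in\Sigma_k$ is realized by a form $f_\lambda$ with algebraic Fourier coefficients and $a_1(f_\lambda)=1$. Distinct newforms have distinct eigensystems, and for these systems we take $f_\lambda$ to be the newform.

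Choose representatives $\alpha_i$ for the left $\Gamma_0(N)$-orbits of integral matrices of determinant $n$ with lower left entry divisible by $N$. They define elements of $K$. For $\gamma\in\Gamma$, write $\alpha_i\gamma=\gamma^{(i)}\alpha_{i'}$ with $\gamma^{(i)}\in\Gamma$. On cocycles, put
\begin{equation}\label{hecke}
(t_nc)(\gamma)=\sum_i\alpha_i^{-1}c(\gamma^{(i)}).
\end{equation}
The Eichler-Shimura isomorphism identifies the cohomology over $\C$ with $M_k\oplus\overline{S_k}$ as a Hecke module. The factor $n^{1-k/2}$ comes from the determinant twist in \eqref{action}. Thus $H^1(\Gamma,V_k)\otimes\C_p$ is a semisimple module for the $t_n$, and its eigensystems are exactly the elements of $\Sigma_k$.

\begin{lemma}\label{kernel}
For $(n,Np)=1$, there is an $r\times r$ matrix $H_n$ over $\Z_p[K]$ which, for every $k$, preserves $\partial V_k+eV_k^r$ and induces $t_n$ on \eqref{H1}.
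\end{lemma}

\begin{pro}
By the cocycle relation, each value $c(\gamma)$ is a $\Z[\Gamma]$-linear combination of the $c(\gamma_i)$, with coefficients independent of the module. So \eqref{hecke} is given on $(1-e)V_k^r$ by a matrix over $\Z[K]$ independent of $k$. Multiply this matrix on the right by $1-e$.\qed
\end{pro}

\section{Spin-scale Duality}\label{s3}

In this section, we compare the action of a family of kernel operators at large spin with its behaviour in the congruence tower. In \S\,\ref{s3.1}, we define symbols. In \S\,\ref{s3.2}, we prove a fibre estimate which is uniform in the spin. In \S\,\ref{s3.3}, we pass to matrices.

For Iwasawa algebras, see Lazard \cite{La}. For Tate algebras, see Bosch-G\"untzer-Remmert \cite[\S\,5.2]{BGR}. We also use Kaplansky's theorem \cite{Ka}: on a compact space, a unital algebra of continuous functions with values in a nonarchimedean field is dense as soon as it separates points.

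\subsection{Symbols}\label{s3.1}

Let $G\subset K$ be the principal congruence subgroup of level $p^2$. We identify it with $\{g\in\mathrm{SL}_2(\Z_p)\mid g\equiv1\bmod p^2\}$. Put
\begin{equation}
R_0=\cO[[G]][[X]]\subset R=\cO[[K]][[X]].
\end{equation}
Since $G$ is a uniform pro-$p$ group, $\cO[[G]]$ is a left and right Noetherian domain, and so is $R_0$. The ring $R$ is free of finite rank over $R_0$ on both sides, and $\cO[[K]]$ is Noetherian. Elements of $R$ can be evaluated at $X=x\in p\Z_p$.

For $g\in G$, with $g^{-1}$ written as in \eqref{action}, set
\begin{equation}
\sigma_n(g)=(cz+d)^\kappa\,\frac{(g^{-1}z-z)^n}{p^nn!}\in\Z_p\langle z,\kappa\rangle.
\end{equation}
Here $(cz+d)^\kappa=\exp(\kappa\log(cz+d))$. Since $g^{-1}z-z\in p^2\Z_p\langle z\rangle$, we have $\Vert\sigma_n(g)\Vert\leqslant p^{-n/2}$, and $\sigma_n(g)$ depends continuously on $g$.

The \emph{symbol} of $a=\sum_la_lX^l\in R_0$ is the sequence
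\begin{equation}
\sigma_n(z,\kappa,s)=\sum_l(ps)^l\int_G\sigma_n(g)\,da_l(g)\in\cO\langle z,\kappa,s\rangle,\quad\Vert\sigma_n\Vert\leqslant p^{-n/2}.
\end{equation}
By Taylor's formula, for $s\in\Z_p$ and $P\in V_k$,
\begin{equation}\label{quant}
a(ps)P=\sum_{n\geqslant0}\sigma_n(z,k-2,s)\,(p\partial_z)^nP.
\end{equation}
For $(\kappa,s)\in\Z_p^2$, put
\begin{equation}
\nu(\kappa,s)=\max_n\Vert\sigma_n(\cdot,\kappa,s)\Vert.
\end{equation}

\begin{lemma}\label{faith}
If $a(ps)\neq0$, then $\nu(\kappa,s)\neq0$ for every $\kappa\in\Z_p$.
\end{lemma}

\begin{pro}
Choose an integral element $z_0\in\overline{\Q}_p$ of degree at least $3$ over $\Q_p$. A fixed point of a nontrivial element of $G$ has degree at most $2$, so $g\mapsto g^{-1}z_0$ is injective on $G$.

If $\nu(\kappa,s)=0$, the measure $(cz_0+d)^\kappa a(ps)$ annihilates every polynomial in the function $g^{-1}z_0$. By Kaplansky's theorem, this measure is zero. Since $(cz_0+d)^\kappa$ is a unit, $a(ps)=0$.\qed
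\end{pro}

\begin{lemma}\label{order}
There is $n_0=n_0(a)$ such that for all $(\kappa,s)\in\Z_p^2$ and $n\geqslant n_0$,
\begin{equation}
\Vert\sigma_n(\cdot,\kappa,s)\Vert\leqslant p^{-1}\nu(\kappa,s).
\end{equation}
\end{lemma}

\begin{pro}
Write $\sigma_n=\sum_i\sigma_{n,i}(\kappa,s)z^i$. The ring $\mathbf{F}\langle\kappa,s\rangle$ is Noetherian, so the ideal generated by the $\sigma_{n,i}$ is generated by finitely many of them, say $\beta_1,\ldots,\beta_u$. This ideal is closed. By the open mapping theorem, there is $C$ such that each $\sigma_{n,i}$ can be written as $\sum_jc_j\beta_j$ with $\Vert c_j\Vert\leqslant Cp^{-n/2}$.

Since $\vert\beta_j(\kappa,s)\vert\leqslant\nu(\kappa,s)$, we obtain $\vert\sigma_{n,i}(\kappa,s)\vert\leqslant Cp^{-n/2}\nu(\kappa,s)$.\qed
\end{pro}

\subsection{Uniform fibre estimate}\label{s3.2}

\begin{prop}\label{fibre}
Let $a\in R_0$ be nonzero. There are a constant $C$ and a finite set $S\subset p\Z_p$ such that for all even $k\geqslant2$ and all $x\in p\Z_p\setminus S$,
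\begin{equation}
\dim\ker\big(a(x)\colon V_k\to V_k\big)\leqslant C.
\end{equation}
\end{prop}

\begin{pro}
Pairing $a$ with a suitable locally constant function on $G$ gives a nonzero element of $\cO[[X]]$. This has finitely many zeros in $p\Z_p$, so $S=\{x\mid a(x)=0\}$ is finite.

Fix $k$ and $x=ps\notin S$, and abbreviate $\sigma_n(z,k-2,s)$ to $\sigma_n(z)$. By Lemma \ref{faith}, we may rescale so that $\max_n\Vert\sigma_n\Vert=1$. Let $n_1$ be the largest index with $\Vert\sigma_{n_1}\Vert=1$. By Lemma \ref{order}, $n_1<n_0$. Choose an integral $z_1\in\C_p$ with $\vert\sigma_{n_1}(z_1)\vert=1$.

We claim that a nonzero $P\in\ker a(x)\otimes\C_p$ cannot vanish to order $\geqslant n_1$ at $z_1$. This gives $\dim\ker a(x)\leqslant n_1<n_0$.

Suppose that it does. Put $y_n=((p\partial_z)^nP)(z_1)$, and rescale $P$ so that $\max_n\vert y_n\vert=1$. Let $n_2$ be the least index with $\vert y_{n_2}\vert=1$. Then $n_2\geqslant n_1$. Apply $(p\partial_z)^{n_2-n_1}$ to \eqref{quant} and evaluate at $z_1$. Every term in which a derivative falls on some $\sigma_n$ has absolute value at most $p^{-1}$. Hence
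\begin{equation}
\Big\vert\sum_n\sigma_n(z_1)\,y_{n+n_2-n_1}\Big\vert<1.
\end{equation}
In this finite sum, the term $n=n_1$ has absolute value one. The terms with $n<n_1$ are smaller by the choice of $n_2$, and those with $n>n_1$ are smaller by the choice of $n_1$. This is a contradiction.\qed
\end{pro}

\subsection{The duality}\label{s3.3}

\begin{theo}\label{dual}
Let $D$ be an $r\times s$ matrix over $R$. At least one of the following holds.
\begin{enumerate}
\item There are a constant $C$ and a finite set $S\subset p\Z_p$ such that
\begin{equation}
\dim\coker\big(D(x)\colon V_k^s\to V_k^r\big)\leqslant C
\end{equation}
for all even $k\geqslant2$ and all $x\in p\Z_p\setminus S$.
\item There is an even $k\geqslant2$ such that $D(x)\colon V_k^s\to V_k^r$ is surjective for only finitely many $x\in p\Z_p$.
\end{enumerate}
\end{theo}

\begin{pro}
Consider the finitely generated right $R_0$-module $Q=R^r/DR^s$. Being a Noetherian domain, $R_0$ satisfies the left and right Ore conditions.

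Suppose that $Q$ is torsion. Finitely many nonzero right ideals of $R_0$ have nonzero intersection. So one nonzero $a\in R_0$ annihilates the images in $Q$ of all the standard basis vectors. This means that $DB=a\,\mathrm{Id}_r$ for a matrix $B$ over $R$. Then (1) follows from Proposition \ref{fibre}.

Suppose that $Q$ is not torsion. It then has a nonzero $R_0$-linear map to the skew field of fractions of $R_0$. Clearing denominators on the left, we obtain a nonzero $R_0$-linear map $\psi\colon R^r\to R_0$ which vanishes on $DR^s$. The map
\begin{equation}
v\mapsto\sum_{t\in G\backslash K}\psi(vt^{-1})\,t
\end{equation}
is nonzero, is right $R$-linear, and vanishes on $DR^s$. It is therefore multiplication by a nonzero row $b\in R^r$ with $bD=0$.

The matrix coefficients of the $V_k$ span the coordinate ring of $\mathrm{PGL}_2$. By Kaplansky's theorem, this ring is dense in the continuous functions on $K$. Hence, for some $k$, the matrix of $b\colon V_k^r\to V_k$ has an entry which is a nonzero element of $\cO[[X]]$. For all but finitely many $x$, we then have $b(x)\neq0$ and $b(x)D(x)=0$ on this fibre. This proves (2).\qed
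\end{pro}

\section{CM Periods}\label{s4}

In this section, we work over $\C$. In \S\,\ref{s4.1}, we view modular forms as functions of lattices. In \S\,\ref{s4.2}, we relate periods to central values. In \S\,\ref{s4.3}, we show that the periods of a nonzero form cannot all vanish along an arithmetic progression.

For the Maass-Shimura operator, see Zagier \cite[\S\,5]{Za}.

\subsection{Marked lattices}\label{s4.1}

Put $M=N^2p^2$. A \emph{marked lattice} is a lattice $\Lambda\subset\C$ together with a lattice $\Lambda'\supset\Lambda$ such that $\Lambda'/\Lambda$ is cyclic of order $M$. We regard $g\in M_k(\Gamma_0(M))$ as a function of marked lattices by
\begin{equation}
g(\tau)=g\big(\Z+\tau\Z\subset\tfrac1M\Z+\tau\Z\big),\quad g(\alpha\Lambda)=\alpha^{-k}g(\Lambda).
\end{equation}

Let $\delta=\frac1{2\pi i}\big(\partial_\tau+\frac{k}{\tau-\bar\tau}\big)$ be the Maass-Shimura operator in weight $k$. The iterate $\delta^jg$ has weight $k+2j$, and we regard it as a function of marked lattices in the same way. For $\vert\xi\vert<1$, put $h_\xi(z)=z-\xi\bar z$. The Taylor expansion of $g$ in the disc model reads
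\begin{equation}\label{taylor}
g(h_\xi\Lambda)=\sum_{j\geqslant0}\delta^jg(\Lambda)\frac{(-4\pi\operatorname{covol}(\Lambda)\,\xi)^j}{j!}.
\end{equation}
Every orientation preserving $\R$-linear automorphism of $\C$ has the form $\alpha h_\xi$ with $\alpha\in\C^\times$.

For $f\in M_k(\Gamma_0(N))$, define the depleted form
\begin{equation}
f^\flat=\sum_{(n,Np)=1}a_n(f)q^n\in M_k(\Gamma_0(M)).
\end{equation}
It is nonzero if $a_1(f)=1$. If $f$ is a newform, $f^\flat$ is a linear combination of the forms $f(t\tau)$ with $t\mid M$.

\subsection{Periods and central values}\label{s4.2}

By \textbf{[HEEG]}, there is an ideal $\mathfrak{N}$ with $\cO_E/\mathfrak{N}\cong\Z/N$. Put $\mathfrak{M}=\mathfrak{N}^2\fp^2$. We mark every fractional ideal $\fa$ by $\mathfrak{M}^{-1}\fa$.

Fix a set $\mathscr{A}$ of representatives of the ideal classes, all prime to $M$, and fix $\chi_*\in\mathscr{X}_w$. Let $c=(c_\fa)_{\fa\in\mathscr{A}}$ be a nonzero vector of algebraic integers. For $g\in M_k(\Gamma_0(M))$ and $m\geqslant k$ with $w\mid m$, define
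\begin{equation}\label{period}
P_m^c(g)=\sum_{\fa\in\mathscr{A}}c_\fa\,\chi_*(\fa)^{m/w}\,\delta^{(m-k)/2}g(\fa).
\end{equation}
Every $\chi\in\mathscr{X}_m$ equals $\epsilon\chi_*^{m/w}$ for a character $\epsilon$ of the class group. We write $P^\epsilon_m$ when $c_\fa=\epsilon(\fa)$.

\begin{prop}\label{wald}
Let $f\in\mathscr{F}_k$, $m\geqslant k$ and $\chi=\epsilon\chi_*^{m/w}$. If $L(1/2,f\times\chi)=0$, then $P_m^\epsilon(f^\flat)=0$.
\end{prop}

\begin{pro}
The form $\delta^{(m-k)/2}f^\flat$ gives a vector in the automorphic representation of $\mathrm{PGL}_2$ generated by $f$. Up to a nonzero factor, $P_m^\epsilon(f^\flat)$ is the integral of this vector over $E^\times\mathbb{A}_\Q^\times\backslash\mathbb{A}_E^\times$ against the unitary character attached to $\chi$. By Waldspurger's theorem \cite[Th\'eor\`eme 2]{Wa}, this integral vanishes on the whole representation when the central value is zero.\qed
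\end{pro}

\subsection{Independence of CM orbits}\label{s4.3}

We use the theorem of Dani-Smillie \cite{DS} in the following form. Let $\Gamma'\subset\mathrm{SL}_2(\R)$ be a lattice, let $(u_t)$ be a unipotent one-parameter subgroup, and suppose that the orbit of a point $x\in\mathrm{SL}_2(\R)/\Gamma'$ is not periodic. Then the sequence $(u_nx)_{n\geqslant1}$ is equidistributed, against all bounded continuous functions.

\begin{prop}\label{indep}
Let $k\geqslant2$ be even and $0\neq g\in M_k(\Gamma_0(M))$. Let $m_0$ and $d>0$ be multiples of $w$. Then $P_m^c(g)\neq0$ for some $m\geqslant k$ with $m\equiv m_0\bmod d$.
\end{prop}

\begin{pro}
Suppose that all these periods vanish.

\emph{Step 1. A linear relation.} Choose $\beta_\fa\in\C$ with $\beta_\fa^w=\chi_*(\fa)$, and put $\Lambda_\fa=\beta_\fa^{-1}\fa$. Since $\vert\beta_\fa\vert^2$ is the norm of $\fa$, all the $\Lambda_\fa$ have the same covolume. By homogeneity,
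\begin{equation}
P_m^c(g)=\sum_\fa c_\fa\,\delta^{(m-k)/2}g(\Lambda_\fa).
\end{equation}
Averaging \eqref{taylor} over the group $\mu_d$ of $d$-th roots of unity selects the terms with $k+2j\equiv m_0\bmod d$. So, for every orientation preserving $\R$-linear automorphism $h$ of $\C$,
\begin{equation}\label{relation}
\sum_{\fa\in\mathscr{A}}\ \sum_{\zeta\in\mu_d/\cO_E^\times}c_\fa\,\zeta^{m_0}\,g(h\zeta\Lambda_\fa)=0.
\end{equation}

Group the pairs $(\fa,\zeta)$ by the class of $\zeta\beta_\fa^{-1}$ in $\C^\times/\R^\times E^\times$. This writes \eqref{relation} as $\sum_i\varphi_i(h)=0$.

The lattices occurring in $\varphi_i$ are commensurable up to real scalars. Thus $\varphi_i$ is a modular form of weight $k$, right invariant under an arithmetic lattice $\Gamma_i\subset\mathrm{SL}_2(\R)$. The cusps of $\Gamma_i$ are the real lines containing a nonzero vector of these lattices. They form the corresponding class in $\C^\times/\R^\times E^\times$, so different $\Gamma_i$ have no cusp in common.

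\emph{Step 2. Each $\varphi_i$ is cuspidal.} Let $\ell$ be a cusp of $\Gamma_i$. Let $a_t$ fix $\ell$ pointwise and multiply a complementary line by $t$. As $t\to\infty$, the value $\varphi_i(a_t)$ tends to a nonzero multiple of the constant term of $\varphi_i$ at $\ell$.

If $\Lambda\cap\ell=0$, the length $\min(a_t\Lambda)$ of a shortest nonzero vector tends to infinity. We have $\vert g(\Lambda)\vert\leqslant C\min(\Lambda)^{-k}$ for all marked lattices, since the finitely many translates of $g$ are bounded on the standard fundamental domain. So $\varphi_{i'}(a_t)\to0$ for $i'\neq i$, and the constant term is zero. Hence each $\varphi_i$ is a cusp form, and is bounded on $\mathrm{SL}_2(\R)$.

\emph{Step 3. Each $\varphi_i$ is zero.} Choose a unipotent element $u\neq1$ of $\Gamma_i$, and let $h\in\mathrm{SL}_2(\R)$. For $i'\neq i$, the line fixed by $u$ is not a cusp of $\Gamma_{i'}$. By the theorem of Dani-Smillie, the points $hu^n\Gamma_{i'}=(huh^{-1})^nh\Gamma_{i'}$ are equidistributed.

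The integral of $\varphi_{i'}$ is zero, since rotations act on it by a nontrivial character. Averaging
\begin{equation}
\varphi_i(h)=-\sum_{i'\neq i}\varphi_{i'}(hu^n)
\end{equation}
over $n$, we get $\varphi_i(h)=0$.

\emph{Step 4. Description of one class.} Choose $\fa_0$ with $c_{\fa_0}\neq0$, and consider a pair $(\fa,\zeta)$ in the class of $(\fa_0,1)$. Write $\zeta\beta_\fa^{-1}=\rho\,\eta\,\beta_{\fa_0}^{-1}$ with $\rho>0$ and $\eta\in E^\times$. Then
\begin{equation}
\eta/\bar\eta=\zeta^2\,(\beta_{\fa_0}/\bar\beta_{\fa_0})\,(\bar\beta_\fa/\beta_\fa).
\end{equation}
For sufficiently divisible $n$, we have $\zeta^{2n}=1$, and $\beta_\fa^n$ and $\beta_{\fa_0}^n$ are generators of $\fa^n$ and $\fa_0^n$. Taking $n$-th powers shows that the ideal $\eta\fa\fa_0^{-1}$ equals its conjugate.

It is therefore a rational multiple of a product $\fd$ of distinct ramified primes. So $\zeta\Lambda_\fa$ is a positive real multiple of $\beta_{\fa_0}^{-1}\fd\fa_0$, as a marked lattice. Two pairs giving the same $\fd$ give the same lattice, by comparison of covolumes, and hence coincide. Thus Step 3 yields a relation
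\begin{equation}\label{ram}
\sum_\fd c'_\fd\,g(h\fd\fa_0)=0\quad\text{for all }h,\qquad c'_{\cO_E}\neq0.
\end{equation}

\emph{Step 5. Removing the ramified primes.} Let $\mathfrak{l}$ be a ramified prime, above the rational prime $l$. Then $l\nmid M$. Write \eqref{ram} as $\psi_0+\psi_1=0$, where $\psi_0$ collects the terms with $\mathfrak{l}\nmid\fd$.

Let $\Delta$ be the group of $\Q$-linear automorphisms of $E$ of determinant one which preserve all the marked lattices $\fd\fa_0$ locally at every prime other than $l$. By strong approximation, $\Delta$ is dense in $\mathrm{SL}_2(\Q_l)$ and in $\mathrm{SL}_2(\R)$. The lattices $\fa_0\otimes\Z_l$ and $\mathfrak{l}\fa_0\otimes\Z_l$ are adjacent vertices of the Bruhat-Tits tree. So $\Delta$ is generated by their two stabilizers, see Serre \cite[\S\,II.1.4]{Se}.

The first stabilizer fixes $\psi_0$, and the second fixes $\psi_1=-\psi_0$. Hence $\psi_0$ is right invariant under $\mathrm{SL}_2(\R)$. As its weight is nonzero, $\psi_0=0$.

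Repeating this for each ramified prime leaves $c'_{\cO_E}g(h\fa_0)=0$ for all $h$. This contradicts $g\neq0$.\qed
\end{pro}

\section{Periods as Eigenvalues of Kernel Operators}\label{s5}

In this section, we interpolate the periods \eqref{period} in both $k$ and $m$. In \S\,\ref{s5.1}, we recall the $p$-adic properties of CM values. In \S\,\ref{s5.2}, we construct the interpolating kernel operator.

For $p$-adic modular functions, see Katz \cite{K75,K76,K78} and \cite[\S\S\,1, 5]{BDP}.

\subsection{CM values of $p$-adic modular forms}\label{s5.1}

Let $\mathscr{B}$ be the Banach space of series in $\C_p[[q]]$ with bounded coefficients, with the supremum norm. Put $\theta=q\,d/dq$. Let $\mathscr{V}\subset\mathscr{B}$ be the closed $\C_p$-span of the series $\theta^jg$, where $j\geqslant0$ and $g$ is a modular form of positive even weight on $\Gamma_0(M)$ with rational Fourier coefficients.

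The next statement is due to Shimura and Katz, see \cite[Theorems 2.4.5, 2.6.7]{K78} and \cite[Proposition 1.12]{BDP}.

\begin{theo}\label{katz}
There are a number field $H$ and a period $\Omega\in\C^\times$, and for each $\fa\in\mathscr{A}$ a unit $\Omega_\fa\in\cO_{\C_p}^\times$ and a $\C_p$-linear functional $\ev_\fa$ on $\mathscr{V}$ of norm at most one, with the following property. If $g\in M_k(\Gamma_0(M))$ has rational Fourier coefficients and $m=k+2j$ with $j\geqslant0$, then
\begin{equation}
\frac{\delta^jg(\fa)}{\Omega^m}\in H,\qquad\ev_\fa(\theta^jg)=\Omega_\fa^m\cdot\frac{\delta^jg(\fa)}{\Omega^m}.
\end{equation}
\end{theo}

Here $\ev_\fa$ evaluates a $p$-adic modular function of tame level $N^2$ at the ordinary elliptic curve $\C/\fa$, with a trivialization of its formal group. Our choice of $\fp$ ensures that the $p$-part of the marking is the canonical subgroup. The bound on the norm is the $q$-expansion principle. One period $\Omega$ serves for all $\fa\in\mathscr{A}$ because these ideals are prime to $p$.

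We also need an elementary fact.

\begin{lemma}\label{coeff}
Let $W$ be a closed subspace of a Banach space over $\Q_p$. If a power series with bounded coefficients in this Banach space takes values in $W$ at $X=py$ for all large integers $y$, then its coefficients lie in $W$.
\end{lemma}

\begin{pro}
These points are dense in $p\Z_p$, so the series modulo $W$ vanishes on $p\Z_p$. If it had a nonzero coefficient, the first one would dominate at small nonzero values of $X$.\qed
\end{pro}

\subsection{Interpolation}\label{s5.2}

Fix the vector $c$. From now on, $\mathbf{F}$ is a finite extension of $\Q_p$ containing $H$ and the numbers $c_\fa$ and $\chi_*(\fa)$. The $\chi_*(\fa)$ are $p$-adic units.

Choose a positive multiple $d$ of $w$ such that
\begin{equation}
n^{d/2}\equiv\chi_*(\fa)^{d/w}\equiv\Omega_\fa^d\equiv1\mod p^2
\end{equation}
for all $\fa\in\mathscr{A}$ and all integers $n$ prime to $p$. For $u\equiv1\bmod p^2$, the series $u^{X/p}=\exp(X\log(u)/p)$ has integral coefficients, and its value at $X=py$ is $u^y$. Fix a multiple $m_0$ of $w$ with $0\leqslant m_0<d$, and put $m(y)=m_0+dy$.

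\begin{prop}\label{inter}
There is an $r\times r$ matrix $A=\sum_lA_lX^l$ over $R$ with the following properties, for every even $k\geqslant2$.
\begin{enumerate}
\item Each $A_l$ preserves $\partial V_k+eV_k^r$, and acts on the $\lambda$-eigenspace of $H^1(\Gamma,V_k)\otimes\C_p$ by a scalar $\Phi_{\lambda,l}\in\cO_{\C_p}$, for $\lambda\in\Sigma_k$.
\item The series $\Phi_\lambda(X)=\sum_l\Phi_{\lambda,l}X^l$ satisfies
\begin{equation}\label{interp}
\Phi_\lambda(py)=\Omega^{-m(y)}P^c_{m(y)}(f_\lambda^\flat)
\end{equation}
for every integer $y$ with $m(y)\geqslant k$.
\end{enumerate}
\end{prop}

\begin{pro}
Fix $k_0$. Let $\mathbb{T}_{k_0}$ be the $\Z_p$-algebra generated by the $t_n$ acting on $\bigoplus_{k\leqslant k_0}H^1(\Gamma,V_k)$. It is reduced, and free of finite rank over $\Z_p$.

For a form $f$ of weight $k\leqslant k_0$ on $\Gamma_0(N)$ with algebraic coefficients, put $\phi_f(t)=a_1(tf)$. In particular, $\phi_{f_\lambda}=\lambda$. The eigensystems separate the elements of $\mathbb{T}_{k_0}\otimes\Q_p$, and $M_k(\Gamma_0(N))$ has a rational basis. So the $\phi_f$ with $f$ rational span $\Hom(\mathbb{T}_{k_0},\Q_p)$.

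For $\phi\in\Hom(\mathbb{T}_{k_0},\C_p)$, define
\begin{equation}
\mathscr{G}_\phi(X)=\sum_{(n,Np)=1}\phi(t_n)\,n^{m_0/2-1}\,(n^{d/2})^{X/p}\,q^n.
\end{equation}
This is a power series in $X$ with bounded coefficients in $\mathscr{B}$. If $f$ has weight $k$, then $\phi_f(t_n)=n^{1-k/2}a_n(f)$, and therefore
\begin{equation}\label{theta}
\mathscr{G}_{\phi_f}(py)=\theta^{(m(y)-k)/2}f^\flat\quad\text{if }m(y)\geqslant k.
\end{equation}
By linearity and Lemma \ref{coeff}, the coefficients of every $\mathscr{G}_\phi$ lie in $\mathscr{V}$. We can thus apply $\ev_\fa$ coefficientwise, and define
\begin{equation}\label{Phi}
\Phi_\phi(X)=\sum_{\fa\in\mathscr{A}}c_\fa\,\frac{\chi_*(\fa)^{m_0/w}}{\Omega_\fa^{m_0}}\Big(\frac{\chi_*(\fa)^{d/w}}{\Omega_\fa^d}\Big)^{X/p}\ev_\fa\big(\mathscr{G}_\phi(X)\big).
\end{equation}
By \eqref{theta} and Theorem \ref{katz},
\begin{equation}\label{values}
\Phi_{\phi_f}(py)=\Omega^{-m(y)}P^c_{m(y)}(f^\flat)\quad\text{if }m(y)\geqslant k.
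\end{equation}

Suppose that $\phi$ takes values in $\Z_p$. Then $\Phi_\phi$ has integral coefficients, since $\Vert\ev_\fa\Vert\leqslant1$. Moreover, $\phi$ is a $\Q_p$-linear combination of functionals $\phi_f$ with $f$ rational. So \eqref{values} and Theorem \ref{katz} give $\Phi_\phi(py)\in\mathbf{F}$ for large $y$. By Lemma \ref{coeff}, $\Phi_\phi\in\cO[[X]]$.

Consequently, the $l$-th coefficient of $\Phi_\phi$ defines a $\Z_p$-linear map $\Hom(\mathbb{T}_{k_0},\Z_p)\to\cO$, that is, an element
\begin{equation}
\Phi_l^{(k_0)}\in\cO\otimes_{\Z_p}\mathbb{T}_{k_0}.
\end{equation}
Formula \eqref{Phi} only involves the numbers $\phi(t_n)$. These elements are therefore compatible with the restriction maps $\mathbb{T}_{k_0+2}\to\mathbb{T}_{k_0}$.

Let $\mathscr{H}$ be the closure, in the ring of $r\times r$ matrices over $\cO[[K]]$, of the $\cO$-algebra generated by the $H_n$. It is compact. By Lemma \ref{kernel}, its elements preserve $\partial V_k+eV_k^r$, and it maps continuously onto $\cO\otimes\mathbb{T}_{k_0}$ for every $k_0$.

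For fixed $l$, the preimages of the $\Phi_l^{(k_0)}$ form a decreasing sequence of nonempty compact sets. Choose $A_l$ in their intersection. Then (1) holds, and (2) is \eqref{values} for $f=f_\lambda$.\qed
\end{pro}

\section{Nonvanishing}\label{s6}

In this section, we combine \S\S\,\ref{s3}, \ref{s4} and \ref{s5}. In \S\,\ref{s6.1}, we bound the number of vanishing periods. In \S\,\ref{s6.2}, we deduce the main theorems.

\subsection{Uniform bounds for periods}\label{s6.1}

\begin{theo}\label{main}
Assume \textbf{[HEEG]} \eqref{heeg}, and fix $c\neq0$ as in \S\,\ref{s4.2}. There is $C$ such that the following hold for every even $k\geqslant2$, with $m$ running through multiples of $w$.
\begin{enumerate}
\item For each $m\geqslant k$, at most $C$ systems $\lambda\in\Sigma_k$ satisfy $P_m^c(f_\lambda^\flat)=0$.
\item For each $\lambda\in\Sigma_k$, at most $C$ values $m\geqslant k$ satisfy $P_m^c(f_\lambda^\flat)=0$.
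\end{enumerate}
\end{theo}

\begin{pro}
There are finitely many classes $m_0$ modulo $d$, so we may restrict to one progression $m(y)$. Take $A$ and $\Phi_\lambda$ from Proposition \ref{inter}. By \eqref{interp} and Proposition \ref{indep},
\begin{equation}\label{nonzero}
\Phi_\lambda\neq0\quad\text{for every $k$ and every }\lambda\in\Sigma_k.
\end{equation}
The coefficients of $\Phi_\lambda$ are integral and lie in a finite extension of $\Q_p$. So $\Phi_\lambda$ has finitely many zeros in $p\Z_p$.

To prove (1), consider the block matrix $D=(A\mid\partial\mid e)$ over $R$. By \eqref{H1}, the cokernel of $D(x)$ on the fibre $V_k$ is the cokernel of $A(x)$ on $H^1(\Gamma,V_k)$. After extending scalars to $\C_p$, it is the sum of the eigenspaces of those $\lambda\in\Sigma_k$ for which $\Phi_\lambda(x)=0$.

For each fixed $k$, this cokernel is zero for all but finitely many $x$, by \eqref{nonzero}. The second alternative of Theorem \ref{dual} is therefore impossible. The first alternative gives a constant $C$ and a finite set $S$ such that
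\begin{equation}
\big\vert\{\lambda\in\Sigma_k\mid\Phi_\lambda(x)=0\}\big\vert\leqslant C\quad\text{for all $k$ and all }x\notin S.
\end{equation}
By \eqref{interp}, this proves (1) whenever $py\notin S$. The remaining values of $m(y)$ are bounded. Since $k\leqslant m(y)$, they involve only finitely many eigensystems, and we enlarge $C$ to cover them.

To prove (2), recall that $\cO[[K]]$ is Noetherian. The right module spanned by the columns of all the $A_l$ is thus spanned by the columns of $A_0,\ldots,A_{l_0}$, for some $l_0$. So
\begin{equation}
A_l=\sum_{i\leqslant l_0}A_iB_{il}
\end{equation}
with kernel operators $B_{il}$.

Let $\psi$ be a nonzero eigenfunctional on $H^1(\Gamma,V_k)\otimes\C_p$ with system $\lambda$, regarded as a functional on $V_k^r$. Then $\psi\circ A_l=\Phi_{\lambda,l}\psi$, and hence
\begin{equation}
\Phi_{\lambda,l}\,\psi=\sum_{i\leqslant l_0}\Phi_{\lambda,i}\,\psi\circ B_{il}.
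\end{equation}
Kernel operators have norm at most one. We obtain $\vert\Phi_{\lambda,l}\vert\leqslant\max_{i\leqslant l_0}\vert\Phi_{\lambda,i}\vert$ for all $l$. By \eqref{nonzero} and the Weierstrass preparation theorem, $\Phi_\lambda$ has at most $l_0$ zeros in $p\Z_p$. Since $l_0$ does not depend on $k$ or $\lambda$, (2) follows.\qed
\end{pro}

\subsection{Proofs of the main theorems}\label{s6.2}

For Theorems \ref{tA} and \ref{tB}, apply Theorem \ref{main} with $c_\fa=\epsilon(\fa)$, for each of the finitely many class group characters $\epsilon$. By Proposition \ref{wald}, a vanishing central value gives a vanishing period. Since distinct newforms have distinct eigensystems, part (1) gives Theorem \ref{tA}, and part (2) gives Theorem \ref{tB}.\qed

For Theorem \ref{tC}, let $\fa_0\in\mathscr{A}$ be homothetic to $\Z+\tau\Z$, and let $c$ be the indicator function of $\fa_0$. For $f\in\mathscr{F}_k$, we have
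\begin{equation}
f^\flat(z)=f(z)-a_p(f)f(pz)+p^{k-1}f(p^2z).
\end{equation}
Evaluating on the marked lattice $\fa_0\subset\fp^{-2}\fa_0$ gives
\begin{equation}
f^\flat(\fa_0)=f(\fa_0)-a_p(f)f(\bar{\fp}\fa_0)+p^{k-1}f(\bar{\fp}^2\fa_0).
\end{equation}
The ideal $\bar{\fp}$ is principal, so all three lattices are homothetic to $\fa_0$. Thus $f(\tau)=0$ implies $P_k^c(f^\flat)=0$. Theorem \ref{main}(1), with $m=k$, completes the proof.\qed

\section{Questions}\label{s7}

In this section, we record three limits of the method.

\subsection{Finitely many zeros in total}

Theorem \ref{tA} allows a bounded number of exceptions for each pair $(k,\chi)$. We do not know whether the total number of exceptions is finite.

\subsection{A fixed character}

The finite set $S$ in Theorem \ref{dual} is harmless above because $m\geqslant k$ forces $m$ to grow with the weight. For a fixed character and growing weight, the root number is $-1$, and the value of $\Phi_\lambda$ is related to generalized Heegner cycles \cite{BDP}. One must then decide whether a specified point belongs to $S$. We do not address this question, nor the nonvanishing of $L(1/2,f)$ itself.

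\subsection{Lower bounds}

Our argument gives no archimedean lower bound for the nonzero central values. In particular, it has no consequence for Landau-Siegel zeros along the lines of \cite{IS}.

\end{document}
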